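\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\PP{\mathbb{P}}\def\EE{\mathbb{E}}
\def\mc{\mathcal}\def\e{\epsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title{Sharp decouplings for manifolds of every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $n>d\ge1$, almost every $d$-dimensional $C^2$ manifold in $\R^n$ is shown to have the largest possible critical exponent $\frac{4n}d-2$ for $l^pL^p$ decoupling. This answers a question of Demeter, Guo and Shi. For curves, and for every $d$ once $n$ is large, we also find exactly how smooth such a manifold can be.
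\end{abstract}

\section{Introduction}

Let $n>d\ge1$ and $k=n-d$. A continuous map $\phi:[0,1]^d\to\R^k$ defines the manifold
$$\mc M=\{\Phi(t):t\in[0,1]^d\},\qquad \Phi(t)=(t,\phi(t)).$$
We say that $\mc M$ is of class $C^s$ if $\phi$ is. For fractional $s$ this is the usual H\"older class. Given a cube $R\subset[0,1]^d$ and an integrable function $g$, put
$$E_Rg(x)=\int_Rg(t)e^{2\pi ix\cdot\Phi(t)}dt,\qquad x\in\R^n,$$
and abbreviate $E=E_{[0,1]^d}$. To a ball $B_N$ with center $x_0$ and radius $N$ we attach the weight $w_{B_N}(x)=(1+|x-x_0|/N)^{-C_w}$, with $C_w>n$ fixed. The dyadic cubes of side length $\delta$ in $[0,1]^d$ form the collection $\mc D_\delta$.

For $p\ge2$ and $N$ a power of $4$, denote by $D_{\mc M}(N,p)$ the best constant in the inequality
\begin{equation}\label{dec}
\|Eg\|_{L^p(w_{B_N})}\le D_{\mc M}(N,p)\Big(\sum_{\Delta\in\mc D_{N^{-1/2}}}\|E_\Delta g\|^p_{L^p(w_{B_N})}\Big)^{1/p}.
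\end{equation}
Demeter, Guo and Shi \cite[Section 9]{DGS} observed that every manifold satisfies
\begin{equation}\label{lower}
D_{\mc M}(N,p)\gtrsim\max\{N^{\frac d2(\frac12-\frac1p)},N^{\frac d2-\frac np}\}.
\end{equation}
The two terms agree at $p=\frac{4n}d-2$. We call $\mc M$ {\em optimal} if, for all $p\ge2$ and $\e>0$,
\begin{equation}\label{optimal}
D_{\mc M}(N,p)\lesssim_{p,\e}N^\e\max\{N^{\frac d2(\frac12-\frac1p)},N^{\frac d2-\frac np}\}.
\end{equation}
They found optimal manifolds for $(d,n)=(3,5)$, and asked whether there is one for each $n>d\ge1$. Our main result says that there is, and that optimality is in fact typical.

\begin{thm}\label{main}
Let $n>d\ge1$. Almost every $d$-dimensional manifold of class $C^2$ in $\R^n$ is optimal.
\end{thm}

``Almost every'' is meant in the sense of prevalence \cite{HSY}. We construct one random function $G_0$, taking values in a compact subset of $C^2$, such that for {\em every} $\phi\in C^2$ the graph of $\phi+G_0$ is almost surely optimal.

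The cases listed as known in \cite{DGS} are $(n-1,n)$, due to Bourgain and Demeter \cite{BD1,BD2}, together with $(2,4)$, $(2,5)$, $(2,9)$ and $(3,5)$. Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ} later computed the decoupling exponents of all quadratic manifolds and characterized the optimal ones; see also \cite{CLMP}. Quadratic manifolds can only be optimal when $k\le d(d+1)/2$. For curves, the exponent $4n-2$ is discussed in \cite{BD2}, and Jung \cite{Ju} reached it for $n=3$. His theorem belongs to the theory of small cap decoupling \cite{DGW,GM}. Recently Jeong and Oh \cite{JO} proved small cap decoupling for the moment curve in all dimensions. Their caps are thickened in the last direction only, so for $n\ge4$ they differ from the caps in \eqref{dec}.
\medskip

The manifolds in Theorem \ref{main} have limited smoothness, and this cannot be avoided. We will see in Section \ref{smooth} that no $C^\infty$ manifold is optimal once $n$ is large in terms of $d$. Our second result locates the exact threshold.

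\begin{thm}\label{threshold}
Assume that $d=1$ and $n\ge7$, or that $d\ge2$ and $n\ge6d\binom{d+4}4$. There is an optimal $d$-dimensional manifold of class $C^s$ in $\R^n$ if and only if
$$s\le s(d,n):=4+\frac{d(d+1)(d+8)}{6\big(n+1-\binom{d+4}4\big)}.$$
\end{thm}

So for fixed $d$ and $\e>0$ and all large $n$, the answer to the question is positive in $C^4$ and negative in $C^{4+\e}$. For curves the threshold is $4+\frac3{n-4}$. In the remaining cases $n\le6$, the same proof applies to the moment curve.

When $n\ge2d$, the typical $C^2$ manifold satisfies considerably more than \eqref{optimal}.

\begin{thm}\label{more}
Let $n\ge2d$. Almost every $d$-dimensional manifold of class $C^2$ in $\R^n$ has the following properties.

(a) If $N=\delta^{-2}$ and $2\le p\le\frac{4n}d-2$, then
\begin{equation}\label{l2}
\|Eg\|_{L^p(w_{B_N})}\lesssim_\e\delta^{-\e}\Big(\sum_{\Delta\in\mc D_\delta}\|E_\Delta g\|^2_{L^p(w_{B_N})}\Big)^{1/2}.
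\end{equation}

(b) If $N=\delta^{-\omega}$ with $1\le\omega\le2$, and $2\le p\le2+\frac{2\omega k}d$, then
$$\|Eg\|_{L^p(w_{B_N})}\lesssim_\e\delta^{-d(\frac12-\frac1p)-\e}\Big(\sum_{\Delta\in\mc D_\delta}\|E_\Delta g\|^p_{L^p(w_{B_N})}\Big)^{1/p}.$$

(c) The restriction estimate $\|Eg\|_{L^{2n/d}(B_N)}\lesssim_\e N^\e\|g\|_{L^{2n/d}}$ holds.
\end{thm}

Testing with random signs shows that the exponent in (c) cannot be lowered for any manifold. Part (a) fails for all quadratic manifolds when $n>2d$, because they contain planar curves, for which $l^2$ decoupling fails beyond $p=6$.
\medskip

We now describe the method. The arguments in \cite{DGS} and \cite{GOZZ} rely on parabolic rescaling, and on lower dimensional decoupling near the sets where transversality fails. For us these sets are not algebraic, and we only know their dimension. Moreover, for the manifolds in Theorem \ref{threshold} the inequality \eqref{dec} is not invariant under rescaling.

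Instead, we encode a function $g$ by a random pair $(X,t)$. Here $X$ is a point where $Eg$ is large and $t$ is a cube that contributes to $Eg(X)$. Decoupling becomes an upper bound for the entropy of $X$ inside a wave packet of $t$. We prove this bound by growing the unit ball into the wave packet through a two parameter family of boxes. The path in the parameter plane is chosen according to how concentrated $t$ is. When $t$ concentrates, ball inflation is less efficient, but $t$ has less entropy, and the second effect pays for the first.

Several ingredients are adapted from earlier work. Ball inflation along osculating spaces is due to Bourgain, Demeter and Guth \cite{BDG}, and performing it in many short steps is Guth's idea \cite{Gu}. Our boxes are analogous to the wave envelopes of \cite{GWZ}. The entropy form of Brascamp--Lieb inequalities goes back to \cite{CC}. The use of random functions to produce extremal Fourier behavior is classical \cite{Ka}.

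Section \ref{trans} states a deterministic decoupling theorem, and reduces the positive results above to it and to a property of random series. That theorem is proved in Sections \ref{entropy}--\ref{final}, and the random series are treated in Section \ref{random}. Section \ref{smooth} contains the negative half of Theorem \ref{threshold} and an open question.

\section{Transversality}\label{trans}

Fix $s\ge2$. Let $m$ be the largest integer strictly smaller than $s$, and assume that $d_m:=\binom{d+m}d-1$ is at most $n$. We work with
\begin{equation}\label{model}
\Phi(t)=\big((t^\alpha)_{1\le|\alpha|\le m},\,G(t)\big),\qquad G\in C^s([0,1]^d,\R^{n-d_m}).
\end{equation}
For $s=2$ this is an arbitrary $C^2$ graph. The coordinate $t^\alpha$ is said to have degree $|\alpha|$, and the coordinates of $G$ are said to have degree $s$. The letter $j$ will range over the set of degrees $\{1,\ldots,m,s\}$, and $n_j$ is the number of coordinates of degree $j$.

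For a dyadic cube $\tau$ with lower corner $z_\tau$ and side length $\rho$, define on $[0,1]^d$
$$G_\tau(z)=\rho^{-s}\Big(G(z_\tau+\rho z)-\sum_{|\alpha|\le m}\frac{\partial^\alpha G(z_\tau)}{\alpha!}(\rho z)^\alpha\Big),\qquad\Phi_\tau(z)=\big((z^\alpha)_\alpha,G_\tau(z)\big).$$
For $1\le l\le m$ consider the linear maps
$$\pi_l(z)\xi=\big(\partial^\alpha(\xi\cdot\Phi_\tau)(z)\big)_{1\le|\alpha|\le l},\qquad\xi\in\R^n.$$
They are bounded, and H\"older continuous of order $s-m$ in $z$, uniformly in $\tau$. Also, $\pi_1$ is uniformly Lipschitz.

Given a degree $h$, let $\mc V_h\subset\R^n$ be the span of the coordinates of degree at most $h$, and put $k_l=\sum_{l<j\le h}n_j$. Write $\rk_\lambda$ for the number of singular values larger than $\lambda$. The {\em defect} of a subspace $U\subset\mc V_h$ at $z$ is
$$\df_\lambda(U,z)=\max_{1\le l\le m}\Big[\dim U-\rk_\lambda(\pi_l(z)|_U)-\frac{k_l}d\rk_\lambda(\pi_1(z)|_U)\Big].$$
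It depends also on $\tau$ and $h$, and it is nondecreasing in $\lambda$. Since $\pi_l(z)$ is bounded from below on $\mc V_l$, for small $\lambda$ we have
\begin{equation}\label{kernel}
\dim U-\rk_\lambda(\pi_l(z)|_U)\le k_l.
\end{equation}

A positive defect signals the failure of a Brascamp--Lieb condition. We ask that large defects occur only on sets of large codimension. The dimensions of similar sets appear in \cite{GGO} for quadratic manifolds.

\begin{defi}\label{deftrans}
Let $\kappa\ge0$. We call $\Phi$ $\kappa$-transverse if there is $C_0\ge1$ with the following property. For each dyadic cube $\tau$ of side length $\rho$, each degree $h$, each subspace $U\subset\mc V_h$, each dyadic $\sigma\le1$ and each $\nu\in\{1,\ldots,d\}$, the set
$$\{z\in[0,1]^d:\df_{\sigma^{C_0}}(U,z)>\kappa(\nu-1)\}$$
meets $O_\e((\rho\sigma)^{-\e}\sigma^{\nu-d})$ cubes of $\mc D_\sigma$, for all $\e>0$.
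\end{defi}

\begin{thm}\label{det}
Let $1\le\omega\le2$. Assume that $\Phi$ is $\kappa$-transverse, that
\begin{equation}\label{degree}
\sum_{j\ge2}jn_j\le2\omega k,
\end{equation}
and that one of the following holds:
$$\text{(i) }\kappa=0;\qquad\text{(ii) }\omega=s=2,\ \kappa=\frac kd;\qquad\text{(iii) }\omega=2,\ (s+2)\kappa\le\frac{2k}d.$$
Then for $N=\delta^{-\omega}$ and $2\le p<\infty$,
\begin{equation}\label{detdec}
\|Eg\|^p_{L^p(w_{B_N})}\lesssim_\e\delta^{-\e}\max\{\delta^{-d(\frac p2-1)},\delta^{\omega k-d(p-2)}\}\sum_{\Delta\in\mc D_\delta}\|E_\Delta g\|^p_{L^p(w_{B_N})}.
\end{equation}
If $\kappa=0$ and $\omega=s=2$, then \eqref{l2} also holds for $2\le p\le\frac{4n}d-2$.
\end{thm}

Our examples come from the random series
\begin{equation}\label{series}
G_0(t)=\sum_{i\ge0}\frac{2^{-is}}{(i+1)^2}\sum_{v\in\Z^d}\psi(2^it-v)\,\Xi_{i,v}(2^it-v).
\end{equation}
Here $\psi$ is smooth, equals $1$ on $[-1,1]^d$ and is supported in $(-2,2)^d$. The $\Xi_{i,v}$ are $n_s\times d$ matrices, all of whose entries are independent and uniformly distributed in $[-1,1]$. The series converges in $C^s$, uniformly in the coefficients.

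\begin{prop}\label{randprop}
The following statements hold almost surely.

(a) Let $s=2$, fix $\phi\in C^2$ and take $G=\phi+G_0$. Then $\Phi$ is $\frac kd$-transverse. If $k\ge d$, it is $0$-transverse.

(b) Let $s>2$ and take $G=G_0$. If $d=1$, then $\Phi$ is $0$-transverse. If $n_s\ge d(d_m+2d)$, then $\Phi$ is $(d_m+2d)$-transverse.
\end{prop}

Let us deduce the results from the Introduction. For $\omega=2$, inequality \eqref{detdec} is the same as \eqref{optimal}. For $s=2$, condition \eqref{degree} always holds. Thus Theorem \ref{main} follows from case (ii), and parts (a) and (b) of Theorem \ref{more} follow from case (i). Part (c) is the case $\omega=1$, $p=2n/d$ of (b), combined with
$$\|E_\Delta g\|^p_{L^p(w_{B_N})}\lesssim N^{n-d(p-1)}\|g\|^p_{L^p(\Delta)}.$$

For the positive half of Theorem \ref{threshold} take $m=4$ and $s=s(d,n)$. Then
$$s=4+\frac{2n_2+n_3}{n-d_4}\in(4,5],$$
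and \eqref{degree} holds with equality for $\omega=2$. If $d=1$ we are in case (i). If $d\ge2$, put $\kappa=d_4+2d\le\frac32\binom{d+4}4$. The lower bound on $n$ gives $k\ge\frac72d\kappa$ and $n_s\ge d\kappa$, so we are in case (iii). Finally, the moment curve corresponds to $d=1$, $m=n$, $n_s=0$, and for it \eqref{degree} holds with $\omega=2$ when $n\le6$.

\section{From decoupling to entropy}\label{entropy}

In this section and the next three we prove Theorem \ref{det}. Put
$$q=\frac{\omega k}d.$$
By summing over translates, it is enough to prove the theorem with $L^p(B_N)$ on the left. By modulating $g$, we may center $B_N$ at the origin. Powers of $\delta$ that serve as side lengths are rounded to powers of two, without further mention. We say that one quantity {\em determines} another if it does so up to $O(1)$ possibilities.

For $z\in[0,1]^d$ and $x\in\R^n$, let $T_z^jx=(\partial^\alpha(x\cdot\Phi)(z))_{|\alpha|=j}$ if $j\le m$, and let $T^s_zx$ consist of the last $n_s$ coordinates of $x$. Together these form a linear map $T_z$ of $\R^n$ which is bounded and has bounded inverse. For $u=(u_j)_j$ define the box
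$$\Lambda_z(u)=\{x:|T^j_zx|_\infty\le\delta^{-u_j}\text{ for all }j\}.$$
Its {\em cells} are the preimages under $T_z$ of the dyadic boxes with side lengths $\delta^{-u_j}$. Taylor's formula gives
\begin{equation}\label{taylor}
\Lambda_z(u)\subset C\Lambda_{z'}(u)\quad\text{if }|z-z'|\lesssim\delta^b\text{ and }u_j-u_i\le(j-i)b\text{ for all }i<j.
\end{equation}
This applies in particular to
$$u_j(a,b)=\min\{a+(j-1)b,\,\omega\},\qquad0\le b\le a\le1.$$

Let $I$ be a large integer and $K=\delta^{-1/I}$. In this section implicit constants may depend on $I$, and $\lessapprox$ allows in addition a factor $(\log\frac1\delta)^{O_I(1)}$. A cube has {\em level} $i$ if it is dyadic with side length $K^{-i}$. Its {\em children} are its subcubes of level $i+1$. For $\theta$ of level $i$, let $\Lambda_\theta=\Lambda_{z_\theta}(u(\frac iI,\frac iI))$, and let $\Lambda_\theta^+$ be the box obtained by adding $\frac1I$ to $u_1$. These are the unit balls of two norms, $\|\cdot\|_\theta$ and $\|\cdot\|_+$. Note that $\Lambda_\theta^+\subset C\Lambda_{\theta'}$ for each child $\theta'$.

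If $f$ is the extension of a function supported in $\theta$, put
$$f^*(x)=\sup_y|f(y)|(1+\|x-y\|_\theta)^{-e_i},\qquad e_i=C_w+(n+1)(I-i+1).$$
We write $F_\theta=(E_\theta g)^*$ and $F=F_{[0,1]^d}$. Since $x\cdot(\Phi(z)-\Phi(z_\theta))=O(1)$ for $x\in\Lambda_\theta$ and $z\in\theta$, the usual reproducing formula gives, for $r\ge1$,
\begin{equation}\label{bern}
f^*(x)^r\lesssim\frac1{|\Lambda_\theta|}\int|f(y)|^r(1+\|x-y\|_\theta)^{-re_i}dy.
\end{equation}

The next lemma selects the children responsible for the size of $F_\theta(x)$. It is the only place where we use orthogonality.

\begin{lem}\label{select}
Let $\theta$ have level $i<I$. To each $x$ we can assign a nonempty set $\mc C(x,\theta)$ of children and a number $\gamma(x,\theta)\ge1$ so that

(a) $F_\theta(x)\lesssim\gamma(x,\theta)F_{\theta'}(x)$ for all $\theta'\in\mc C(x,\theta)$;

(b) $\gamma(x,\theta)\lessapprox\#\mc C(x,\theta)$;

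(c) for each cell $\Omega$ of $\Lambda^+_\theta$ and all $\mu,\gamma\ge1$, the set
$$\{x\in\Omega:\#\mc C(x,\theta)\le\mu,\ \gamma(x,\theta)\ge\gamma\}$$
meets $\lessapprox K^d\mu\gamma^{-2}$ cells of $\Lambda_\theta$.
\end{lem}

\begin{proof}
Fix $\Omega$ and a point $x_\Omega\in\Omega$. Each $F_{\theta'}$ is comparable to $F_{\theta'}(x_\Omega)$ on $\Omega$. Let $A$ be the largest of these values. Discard the children whose value is at most $K^{-d}A$, and sort the others by dyadic value into $O(\log K)$ classes. For a class $\mc C$, let $A_{\mc C}$ be its largest value and let $f_{\mc C}=\sum_{\theta'\in\mc C}E_{\theta'}g$. On $\Omega$ we have
$$F_\theta\le C'A+\sum_{\mc C}f^*_{\mc C},\qquad f^*_{\mc C}\lesssim A_{\mc C}\#\mc C,$$
for some constant $C'\ge1$. If $F_\theta(x)\le2C'A$, select a single child with value $A$ and put $\gamma(x,\theta)=1$. Otherwise select a class with $F_\theta(x)\lessapprox f^*_{\mc C}(x)$ and put $\gamma(x,\theta)=F_\theta(x)/A_{\mc C}$. Then (a) and (b) hold.

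Points of the first kind matter in (c) only when $\gamma=1$, and $\Omega$ meets $O(K^d)$ cells in all. For the others, let $x_1,x_2,\ldots\in\Omega$ lie in distinct cells of $\Lambda_\theta$. By \eqref{bern},
$$\sum_rf^*_{\mc C}(x_r)^2\lesssim\frac1{|\Lambda_\theta|}\int|f_{\mc C}(y)|^2(1+\|x_\Omega-y\|_+)^{n+1-2e_i}dy.$$
In the variables $y_1,\ldots,y_d$ the weight varies slowly at scale $K^{i+1}$, and $E_{\theta'}g$ has Fourier support in $\theta'$. By local $L^2$ orthogonality we may replace $|f_{\mc C}|^2$ with $\sum_{\theta'\in\mc C}|E_{\theta'}g|^2$. Now $|E_{\theta'}g(y)|\lesssim A_{\mc C}(1+\|x_\Omega-y\|_+)^{e_{i+1}}$ and $e_i-e_{i+1}=n+1$. Hence
$$\sum_rf^*_{\mc C}(x_r)^2\lesssim K^dA_{\mc C}^2\#\mc C.$$
Since $\gamma(x,\theta)A_{\mc C}\lessapprox f^*_{\mc C}(x)$ whenever $\mc C$ is selected at $x$, summing over the classes gives (c).
\end{proof}

We now define the random pair. Choose $X\in\Z^n\cap B_{N+n}$ with probability proportional to $F(X)^p$. Starting from $[0,1]^d$, repeatedly replace the current cube $\theta$ by a uniformly chosen member of $\mc C(X,\theta)$, until a cube $t\in\mc D_\delta$ is reached. Let $\PP_0$ be the law of $(X,t)$. Write $t_a$ for the dyadic cube of side length $\delta^a$ containing $t$, and
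$$\mu_i=\#\mc C(X,t_{i/I}),\qquad\gamma_i=\gamma(X,t_{i/I}).$$
For $0\le b\le a\le1$ let
$$Z_{a,b}=\big(t_b,\ \text{the cell of }\Lambda_{z_{t_b}}(u(a,b))\text{ containing }X\big).$$
If $a\le a'$ and $b\le b'$, then $Z_{a',b}$ is a function of $Z_{a,b}$, and by \eqref{taylor} the pair $(Z_{a,b},t_{b'})$ determines $Z_{a',b'}$.

Next we make these variables nearly uniform. There are $\delta^{-O(1)}$ pairs $(X,t)$, so we may discard those of probability less than a large power of $\delta$. For all $a,b,c\in\frac1I\Z\cap[0,1]$ with $b\le a$, pigeonhole the dyadic size $\varrho$ of the $\PP_0$-probability of the value taken by $(Z_{a,b},t_c)$. This yields an event of probability $\gtrapprox1$. Let $\PP$ be $\PP_0$ conditioned on it. Then $\PP\lessapprox\PP_0$, and under $\PP$ each of these variables takes $\lesssim1/\varrho$ values, each with probability $\lessapprox\varrho$. From now on, expectations and Shannon entropies $H(\cdot)$ refer to $\PP$.

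If Theorem \ref{det} were false, it would fail by a fixed power of $\delta$ along a sequence $\delta\to0$, $g=g_\delta$. We fix an arbitrary such sequence and let $I\to\infty$ so slowly that the factors hidden in $\lessapprox$, raised to the power $I$, are $\delta^{-o(1)}$. Limits are taken along a fixed nonprincipal ultrafilter, so that every bounded sequence converges. Square brackets denote normalized limits,
$$H[\,\cdot\mid\cdot\,]=\lim\frac{H(\,\cdot\mid\cdot\,)}{\log(1/\delta)}.$$
They obey all the Shannon inequalities, and they do not see $O(1)$ ambiguities.

After changing $a,b,c$ by at most $\e$, the variable $(Z_{a,b},t_c)$ is known up to $\delta^{-O(\e)}$ possibilities. Hence for all real parameters, this variable takes at most $\delta^{-H-o(1)}$ values, each with probability at most $\delta^{H-o(1)}$, where $H=H[Z_{a,b},t_c]$. A union bound gives the following principle.
\begin{itemize}
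\item[(U)] Suppose that on an event whose probability has a positive limit, each value of $Z_{a,b}$ is compatible with at most $\delta^{-r-o(1)}$ values of $t_c$. Then $H[t_c\mid Z_{a,b}]\le r$.
\end{itemize}

Define
$$\beta(a)=H[t_a\mid X],\qquad\Gamma(a)=\lim\frac{\EE\sum_{i<aI}\log\gamma_i}{\log(1/\delta)},\qquad S(a)=da-2\Gamma(a)+\beta(a).$$
The relative entropy of $\PP$ with respect to $\PP_0$ is $o(\log\frac1\delta)$. By the chain rule it is the sum of the nonnegative terms
\begin{equation}\label{KL}
\log\sum_xF(x)^p-p\,\EE\log F(X)-H(X)\quad\text{and}\quad\EE\log\mu_i-H(t_{\frac{i+1}I}\mid X,t_{\frac iI}).
\end{equation}
So $\beta(a)$ is the normalized limit of $\EE\sum_{i<aI}\log\mu_i$. By Lemma \ref{select}(b),
\begin{equation}\label{GB}
0\le\Gamma(a')-\Gamma(a)\le\beta(a')-\beta(a)\le d(a'-a)\qquad(a\le a').
\end{equation}
In particular $S$ is nondecreasing, and it has slope $d$ on every interval where $\beta$ is constant.

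\begin{lem}\label{orth}
Let $b+\e\le y\le1-\e$, and let $z$ be the corner of $t_{y+\e}$. Then
$$H\big[\lfloor\delta^yT^1_zX\rfloor\mid Z_{y+\e,b},t_{y+\e}\big]\le S(y+\e)-S(y).$$
\end{lem}

\begin{proof}
We reveal $T^1_zX$ one level at a time, from coarse to fine. Let $[\frac iI,\frac{i+1}I]\subset[y,y+\e]$ and $\theta=t_{i/I}$. For $j\ge2$ we have $u_j(y+\e,b)\le u_j(\frac iI,\frac iI)$. So by \eqref{taylor}, the conditioning and the value of $T_z^1X$ up to $K^{i+1}$ determine the cell of $\Lambda_\theta^+$ containing $X$. Once the dyadic sizes of $\mu_i$ and $\gamma_i$ are revealed, Lemma \ref{select}(c) leaves $\lessapprox K^d\mu_i\gamma_i^{-2}$ choices for the cell of $\Lambda_\theta$. This cell determines $T^1_zX$ up to $K^i$. Take logarithms and expectations, and sum over $i$.
\end{proof}

The rest of the proof compares the two Lipschitz functions
\begin{align*}
W(a,b)&=H[X\mid Z_{a,b},t]-S(a),\\
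Y(a,b)&=d(a+b)-2\Gamma(a)+H[t_a\mid Z_{a,b}]
\end{align*}
on the triangle $0\le b\le a\le1$. Both vanish at $(0,0)$. Roughly speaking, $W$ is the entropy of $X$ in the normal directions of the box. Its trivial upper bound is
$$A(a,b)=\sum_{j\ge2}n_ju_j(a,b).$$

\begin{lem}\label{basic}
If $a\le a'$ and $b\le b'$, then
\begin{align}
W(a',b')-W(a,b)&\le A(a',b')-A(a,b),\label{Wtriv}\\
Y(a',b)-Y(a,b)&\ge S(a')-S(a)+H[t_{a'}\mid Z_{a',b}]-H[t_{a'}\mid Z_{a,b}]\ge S(a')-S(a),\label{Ya}\\
Y(a',b')-Y(a',b)&\ge d(b'-b)-H[t_{b'}\mid Z_{a',b}]\ge0.\label{Yb}
\end{align}
\end{lem}

\begin{proof}
By the chain rule,
\begin{equation}\label{Winc}
W(a',b')-W(a,b)=H[Z_{a,b}\mid Z_{a',b'},t]-(S(a')-S(a)).
\end{equation}
If $a=a'$, counting cells gives \eqref{Wtriv}. If $b=b'$, split $[a,a']$ into intervals of length $\e$. On all but the first, use Lemma \ref{orth} for the coordinates of degree one and count cells for the rest. Then let $\e\to0$. The general case of \eqref{Wtriv} is a combination of these two. The other inequalities follow from
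$$H[t_{a'}\mid Z_{a,b}]\ge H[t_a\mid Z_{a,b}]+\beta(a')-\beta(a)$$
and from $H[t_{a'}\mid Z_{a',b}]\le H[t_{b'}\mid Z_{a',b}]+H[t_{a'}\mid Z_{a',b'}]$.
\end{proof}

\begin{prop}\label{key}
We have $W(1,1)\le qY(1,1)=2q(d-\Gamma(1))$. If $\kappa=0$ and $\omega=s=2$, then also $W(1,1)\le q(d-2\Gamma(1)+H[t])$.
\end{prop}

This will be proved in Section \ref{final}. We end the present section by showing that it suffices.

\begin{proof}[Proof of Theorem \ref{det}]
Abbreviate $\|\cdot\|=\|\cdot\|_{L^p(w_{B_N})}$ and $\Gamma=\Gamma(1)$. By \eqref{KL} and Lemma \ref{select}(a),
$$\log\|Eg\|^p_{L^p(B_N)}\le p\,\EE\log F_t(X)+H(X)+(p\Gamma+o(1))\log\tfrac1\delta.$$
By \eqref{bern}, the sum of $|\Lambda_t|\sup F_t^p$ over the cells of $\Lambda_t$ that meet $B_{N+n}$ is $\lesssim\|E_tg\|^p$. Since $|\Lambda_t|\sim\delta^{-d-\omega k}$, Jensen's inequality gives
$$p\,\EE\log F_t(X)+H(Z_{1,1}\mid t)\le\EE\log\|E_tg\|^p-(d+\omega k-o(1))\log\tfrac1\delta.$$
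Also $H[X]=H[t]+H[Z_{1,1}\mid t]+W(1,1)+S(1)-\beta(1)$. Combining these three facts,
$$\log\|Eg\|^p_{L^p(B_N)}\le\EE\log\|E_tg\|^p+H(t)+(\chi+o(1))\log\tfrac1\delta,$$
where $\chi=(p-2)\Gamma+W(1,1)-qd$.

By \eqref{Wtriv} we have $W(1,1)\le qd$. Together with Proposition \ref{key} this gives
$$\chi\le(p-2)\Gamma+\min\{0,q(d-2\Gamma)\}.$$
On $0\le\Gamma\le d$ the right side is largest at $\Gamma=d/2$ or at $\Gamma=d$, where it equals $d(\frac p2-1)$ and $d(p-2)-\omega k$. As $\EE\log\|E_tg\|^p+H(t)\le\log\sum_\Delta\|E_\Delta g\|^p$, inequality \eqref{detdec} cannot fail by a power of $\delta$.

For \eqref{l2} we have $\frac p2-1\le q$, so the second part of Proposition \ref{key} gives
$$\chi\le(p-2)\Gamma+\min\{0,q(H[t]-2\Gamma)\}\le(\tfrac p2-1)H[t].$$
It remains to note that $\EE\log\|E_tg\|^p+\frac p2H(t)\le\frac p2\log\sum_\Delta\|E_\Delta g\|^2$.
\end{proof}

\section{From random vectors to subspaces}\label{linear}

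We need a Brascamp--Lieb inequality that tolerates a small power loss in transversality. The following lemma provides one. Its proof is a version for convex bodies of the critical subspace method of \cite{BCCT}. Closely related inequalities are due to Maldague \cite{Ma} and to B\'enard and He \cite{BH}.

\begin{lem}\label{lin}
Let $0<\eta<1$, $C\ge1$, and let $L$ be large in terms of $\eta,C,n$. Let $V$ be a random vector in $\Z^n$ with $|V|\le L$. There is a probability measure $\mathfrak m$ on the subspaces of $\R^n$ such that
$$H(V)\le\Big(\int\dim U\,d\mathfrak m(U)+O_n(\eta)\Big)\log L$$
and, for every linear map $\pi:\R^n\to\R^{n'}$ with $n'\le n$ and $\|\pi\|\le C$,
$$H(\lfloor\pi V\rfloor)\ge\Big(\int\rk_{L^{-\eta}}(\pi|_U)\,d\mathfrak m(U)-O_n(\eta)\Big)\log L.$$
\end{lem}

\begin{proof}
We consider symmetric convex bodies $K$ with $B_1\subset K\subset B_L$, and write $K\vee K'$ for the convex hull of their union. Let $v(K)=\log(|K|/|B_1|)$. By John's theorem, $K$ is comparable to a box. Tile $\R^n$ by translates of this box, and let $H_K$ be the entropy of the tile containing $V$. Up to errors $O(1)$ we have
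\begin{gather*}
0\le H_K-H_{K'}\le v(K')-v(K)\quad\text{if }K\subset K',\\
H_{K\cap K'}+H_{K\vee K'}\le H_K+H_{K'},\qquad v(K\cap K')+v(K\vee K')=v(K)+v(K').
\end{gather*}
Indeed, the tiles for $K$ and $K'$ together determine the tile for $K\cap K'$, and each of them determines the tile for $K\vee K'$. The last identity follows by diagonalizing two ellipsoids simultaneously. Let $M=\lceil1/\eta\rceil$. Below we ignore errors $O(M)$.

Put $K_0=B_L$ and $K_M=B_1$. For $1\le i<M$, choose $K_i\subset K_{i-1}$ minimizing $H_K+\frac iMv(K)$ among $K\subset K_{i-1}$, up to an error $1$. Then for $1\le i\le M$,
\begin{align}
H_{K_i}-H_{K_{i-1}}&\le\tfrac iM(v(K_{i-1})-v(K_i)),\label{up}\\
H_K-H_{K_{i-1}}&\ge\tfrac{i-1}M(v(K_{i-1})-v(K))\quad\text{for all }K\subset K_{i-1}.\label{down}
\end{align}
Summing \eqref{up} gives
\begin{equation}\label{sumup}
H(V)\le\frac1M\sum_{i=1}^Mv(K_i)+\frac nM\log L.
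\end{equation}

Given $\pi$, let $K=\{x\in B_L:|\pi x|\le C\}$ and $K_i'=(K\vee K_i)\cap K_{i-1}$. The relations above and \eqref{down} give
$$H_{K\vee K_i}-H_{K\vee K_{i-1}}\ge H_{K'_i}-H_{K_{i-1}}\ge\tfrac{i-1}M\big(v(K\vee K_{i-1})-v(K\vee K_i)\big).$$
We sum over $i$ and obtain
\begin{equation}\label{sumdown}
H(\lfloor\pi V\rfloor)\ge H_K\ge\frac1M\sum_{i=1}^M\big(v(K\vee K_i)-v(K)\big)\ge\frac1M\sum_{i=1}^M\log\mc N(\pi K_i),
\end{equation}
where $\mc N$ is the covering number by unit balls.

Each $K_i$ is comparable to an ellipsoid with semiaxes between $1$ and $L$. For $0\le y\le1$, let $U_{i,y}$ be the span of its semiaxes of length at least $L^y$. Then $v(K_i)=\log L\int_0^1\dim U_{i,y}\,dy$. The image of this ellipsoid under $\pi$ has at least $\rk_{L^{-\eta}}(\pi|_{U_{i,y}})$ semiaxes of length at least $L^{y-\eta}$. Hence
$$\log\mc N(\pi K_i)\ge\log L\int_\eta^1\rk_{L^{-\eta}}(\pi|_{U_{i,y}})\,dy.$$
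By \eqref{sumup} and \eqref{sumdown}, we may take for $\mathfrak m$ the law of $U_{i,y}$ with $i$ and $y$ uniformly distributed.
\end{proof}

\section{Ball inflation}\label{inflation}

Throughout this section we fix $0\le b\le a<1$. Let $h$ be the largest degree with $a+(h-1)b<\omega$. The sides of our box of degree larger than $h$ have already reached their final length $N$. Fix $a^*\in(a,1]$ with $a^*+(h-1)b<\omega$.

The maps $\pi_l$, the numbers $k_l$ and the defect will refer to this $h$ and to the cube $\tau=t_b$, whose side length is $\rho=\delta^b$. Let $\zeta=(z_t-z_\tau)/\rho$ be the position of $t$ inside $\tau$. We say that $\nu\in\{1,\ldots,d\}$ {\em occurs} if there are $y\in(a,a^*]$ and $\eta>0$ such that
$$\lim\EE\sup_{U\subset\mc V_h}\PP\big(\df_{\delta^\eta}(U,\zeta)>\kappa(\nu-1)\,\big|\,Z_{y,b}\big)>0.$$
Let $\nu=\nu(a,b)$ be the largest number that occurs, and $\nu=0$ if none does. This number controls both a gain and a loss. We begin with the gain.

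\begin{lem}\label{gain}
If $a'-a\ge0$ and $\e\ge0$ are small enough, then
$$H[t_{b+\e}\mid Z_{a',b}]\le(d-\nu)\e.$$
\end{lem}

\begin{proof}
This is trivial for $\nu=0$. Otherwise take $y,\eta$ as above, and choose $U$ as a function of $Z_{y,b}$ so as to attain at least half of the supremum. Let $\e<\eta/C_0$ and apply Definition \ref{deftrans} with $\sigma=\delta^\e$. On the event $\df_{\delta^\eta}(U,\zeta)>\kappa(\nu-1)$, each value of $Z_{y,b}$ is compatible with at most $\delta^{-(d-\nu)\e-o(1)}$ values of $t_{b+\e}$. By (U) the claim holds for $a'=y$. It then holds for $a'\le y$, since $Z_{y,b}$ is a function of $Z_{a',b}$.
\end{proof}

The loss is the last term in the main result of this section.

\begin{prop}\label{inflate}
Assume $\nu<d$. If $a'-a\ge0$ and $b'-b\ge0$ are small enough and $b'\le a'$, then
\begin{align*}
W(a',b')-W(a,b)\le{}&\sum_{2\le j\le h}\frac{n_j}d\Big(Y\big(a'+(j-1)(b'-b),b\big)-Y(a,b)\Big)\\
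&+\kappa\nu\big(a'-a+(s-1)(b'-b)\big).
\end{align*}
\end{prop}

We first study a single short step. Let $\e>0$, $\e'=\e/(s-m)$ and $a+\e'\le y\le a^*-\e$. Write
$$Z=Z_{y,b},\qquad Z^+=Z_{y+\e,b},\qquad\bar t=t_{b+\e'},\qquad\bar\zeta=(z_{\bar t}-z_\tau)/\rho.$$
Define the linear map $x\mapsto\xi(x)$ by
$$\xi(x)=\delta^y\Big(\Big(\rho^{|\alpha|-1}\frac{\partial^\alpha(x\cdot\Phi)(z_\tau)}{\alpha!}\Big)_{1\le|\alpha|\le m},\ \rho^{s-1}T^s_{z_\tau}x\Big).$$
Then $\xi(x)\cdot\Phi_\tau(z)=\delta^y\rho^{-1}x\cdot(\Phi(z_\tau+\rho z)-\Phi(z_\tau))$, and therefore
\begin{equation}\label{jets}
\pi_l(z)\xi(x)=\big(\delta^{y+(j-1)b}\,T^j_{z_\tau+\rho z}x\big)_{j\le l}.
\end{equation}
Let $x_Z$ and $x_{Z^+}$ be the corners of the two cells, and put
$$V=\lfloor\xi(x_Z-x_{Z^+})\rfloor,\qquad V_l=\lfloor\pi_l(\bar\zeta)V\rfloor.$$
The vector $V$ lies in $\mc V_h$, has length $O(\delta^{-\e})$, and satisfies $\xi(X)=\xi(x_{Z^+})+V+O(1)$. Given $Z^+$, the variables $V$ and $Z$ determine each other. By our choice of $\e'$, the map $\pi_l$ varies by $O(\delta^\e)$ over the rescaled cube $\bar t$. So \eqref{jets} has the following consequence.
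\begin{itemize}
\item[(J)] Given $Z^+$, $\bar t$ and a point $z\in\bar t$, the values of $T^j_zX$ up to $\delta^{-y-(j-1)b}$, for $j\le l$, determine $V_l$.
\end{itemize}

\begin{lem}\label{charge}
We have
$$H[V_1\mid Z^+,t_{y+\e}]\le S(y+\e)-S(y),\qquad H[V_1\mid Z^+,\bar t\,]\le Y(y+\e,b)-Y(y,b).$$
\end{lem}

\begin{proof}
The first bound follows from (J) and Lemma \ref{orth}. The two left sides differ by the mutual information of $V_1$ and $t_{y+\e}$ given $(Z^+,\bar t\,)$. Now $V_1$ is a function of $(Z,\bar t\,)$, and $\bar t$ is a function of $t_{y+\e}$. So this difference is at most the mutual information of $Z$ and $t_{y+\e}$ given $Z^+$, which is $H[t_{y+\e}\mid Z^+]-H[t_{y+\e}\mid Z]$. Apply \eqref{Ya}.
\end{proof}

\begin{lem}\label{shell}
Assume $\nu<d$. Let $0<\eta<1$ and $M=\lceil\eta^{-2}\rceil$. For $1\le l\le m$,
\begin{align*}
H[Z\mid Z^+,\bar t,V_l]\le{}&\frac{k_l}d\big(Y(y+\e,b)-Y(y,b)\big)+(\kappa\nu+O(\eta))\e\\
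&+M\big(H[\,\bar t\mid Z^+]-H[\,\bar t\mid Z]\big),
\end{align*}
with an implicit constant independent of $\e$ and $y$.
\end{lem}

\begin{proof}
Let $t^1,\ldots,t^M$ be copies of $t$ that are conditionally independent given $Z$. Superscripts will indicate the corresponding copies of $\zeta,\bar t,\bar\zeta,V_l$. Put $\mathbf t=(\bar t^1,\ldots,\bar t^M)$ and $\lambda=\delta^{\eta\e/2}$.

The conditions $\df_\lambda(U,z)>\kappa\nu$, regarded as conditions on the matrices $\pi_l(z)$ with parameters $U$ and $\lambda$, form a fixed semialgebraic family. Such a family has finite Vapnik--Chervonenkis dimension \cite[Chapter 5]{vdD}. For a family of finite VC dimension and $M$ independent samples, the expected supremum of the difference between empirical frequency and probability is $O(M^{-1/2})$ \cite[Section 8.3]{Ve}. We apply this conditionally on $Z$. Since $\nu+1$ does not occur, we get
$$\lim\EE\sup_U\frac1M\#\{i:\df_\lambda(U,\zeta^i)>\kappa\nu\}=O(\eta).$$
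Let $L\sim\delta^{-\e}$ be a bound for $|V|$. For small $\delta$ we have $L^{-\eta}+\|\pi_l(\zeta^i)-\pi_l(\bar\zeta^i)\|\le\lambda$, and so $\df_{L^{-\eta}}(U,\bar\zeta^i)\le\df_\lambda(U,\zeta^i)$. Defects never exceed $n$. Therefore
$$\lim\EE\sup_U\frac1M\sum_{i=1}^M\df_{L^{-\eta}}(U,\bar\zeta^i)\le\kappa\nu+O(\eta).$$

Condition on $(Z^+,\mathbf t)$. This fixes the maps $\pi_l(\bar\zeta^i)$, so we can apply Lemma \ref{lin} in $\mc V_h$ to the conditional law of $V$. After averaging,
\begin{align*}
H[Z\mid Z^+,\mathbf t]&\le\frac1M\sum_{i=1}^M\Big(H[V^i_l\mid Z^+,\mathbf t]+\frac{k_l}dH[V^i_1\mid Z^+,\mathbf t]\Big)+(\kappa\nu+O(\eta))\e\\
&\le H[V_l\mid Z^+,\bar t\,]+\frac{k_l}dH[V_1\mid Z^+,\bar t\,]+(\kappa\nu+O(\eta))\e.
\end{align*}
By conditional independence,
$$H[Z\mid Z^+]-H[Z\mid Z^+,\mathbf t]=H[\mathbf t\mid Z^+]-H[\mathbf t\mid Z]\le M\big(H[\,\bar t\mid Z^+]-H[\,\bar t\mid Z]\big).$$
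Finally, $V_l$ is a function of $(Z,\bar t\,)$, so $H[Z\mid Z^+,\bar t,V_l]\le H[Z\mid Z^+]-H[V_l\mid Z^+,\bar t\,]$. Combine these three estimates with Lemma \ref{charge}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inflate}]
Put $y_j=a'+(j-1)(b'-b)$. We may assume $y_h\le a^*$. For $a\le y\le y_h$, let $X_y$ be the cell containing $X$ of the box
$$\Lambda_{z_t}\big(\min\{u(a',b'),u(y,b)\}\big),$$
where the minimum is taken in each coordinate. Given $t$, the variables $X_a$ and $Z_{a,b}$ determine each other, and so do $X_{y_h}$ and $Z_{a',b'}$. Split $[a,y_h]$ into intervals $[y,y+\e]$. The chain rule gives
$$H[Z_{a,b}\mid Z_{a',b'},t]=\sum_yH[X_y\mid X_{y+\e},t].$$
There are $O(1)$ intervals that start before $a+\e'$ or contain some $y_j$. They contribute $O(\e)$. Consider any other interval. The pair $(X_{y+\e},t)$ determines $Z^+$, and together with $Z$ it determines $X_y$.

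If $y<y_1=a'$, put $l=1$. By Lemma \ref{charge},
$$H[X_y\mid X_{y+\e},t]\le S(y+\e)-S(y)+H[Z\mid Z^+,\bar t,V_l].$$
If $y>y_1$, let $l\le m$ be the largest integer with $y_l<y$. For $j\le l$ we have $u_j(a',b')\le y+(j-1)b$. By (J), the pair $(X_{y+\e},t)$ then determines $V_l$, and so
$$H[X_y\mid X_{y+\e},t]\le H[Z\mid Z^+,\bar t,V_l].$$
In both cases $k_l$ is the sum of $n_j$ over those $2\le j\le h$ for which $y<y_j$.

Now apply Lemma \ref{shell} and sum over the intervals. Up to $O(\e)$, the increments of $S$ cancel against the last term in \eqref{Winc}, and the increments of $Y$ add up to the sum in the proposition. The variable $\bar t$ is the same for all intervals. So the nonnegative terms $H[\,\bar t\mid Z^+]-H[\,\bar t\mid Z]$ telescope, and their sum is at most $H[\,\bar t\mid t_b]\le d\e'$. We have proved the proposition with an error $O(\eta)+O(M\e)$. Let $\e\to0$, and then $\eta\to0$.
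\end{proof}

\section{The iteration}\label{final}

In this section we prove Proposition \ref{key}. Put $\Psi=W-qY$. We must travel from $(0,0)$ to $(1,1)$ with no net increase in $\Psi$. The next lemma describes the admissible directions at a point where $\nu<d$.

\begin{lem}\label{step}
Let $0\le b\le a<1$ and $\nu(a,b)<d$. Let $v\ge0$, with $v\le1$ if $b=a$, satisfy
\begin{equation}\label{slope}
\sum_{2\le j\le h}n_j(1+(j-1)v)\le\omega k,\qquad\kappa(1+(s-1)v)\le qv.
\end{equation}
Then, along a sequence $\e\to0^+$,
$$\Psi(a+\e,b+v\e)\le\Psi(a,b)+o(\e).$$
\end{lem}

\begin{proof}
Let $f(\e)=Y(a+\e,b)-Y(a,b)$ and $c=\limsup_{\e\to0^+}f(\e)/\e\in[0,\infty)$. Choose a sequence along which $f(\e)/\e\to c$. Along it we have $f(r\e)\le rf(\e)+o(\e)$ for every fixed $r\ge1$. Proposition \ref{inflate} and \eqref{slope} then give
\begin{equation}\label{Wstep}
W(a+\e,b+v\e)-W(a,b)\le qf(\e)+q\nu v\e+o(\e).
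\end{equation}
On the other hand, \eqref{Yb} and Lemma \ref{gain} give $Y(a+\e,b+v\e)-Y(a,b)\ge f(\e)+\nu v\e$.
\end{proof}

Where $\nu=d$ we will have to increase $b$ alone, and this may increase $\Psi$. However, it only happens on intervals where $\beta$ is constant. The parameter $a$ has crossed those intervals earlier, and we arrange for $\Psi$ to have decreased at that time.

\begin{proof}[Proof of Proposition \ref{key}]
Let $r=(\omega-1)k$ and $\widetilde A(a,b)=A(a,b)-\omega ka$. The function $\widetilde A(a,a)$ is concave and vanishes at $0$ and $1$, so it is nonnegative.

Fix $\eta>0$. Let $\mc Z$ be the union of the maximal intervals of positive length on which $\beta$ is constant. Let $\mc Z_0$ be a union of finitely many of them with $r|\mc Z\setminus\mc Z_0|\le\eta$. Consider the points of the triangle that satisfy
\begin{align}
\Psi(a,b)+r|\mc Z_0\cap[0,a]|-r|\mc Z\cap[0,b]|&\le\eta a,\label{inv1}\\
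\Psi(a,b)-\widetilde A(a,b)&\le\eta+\eta a.\label{inv2}
\end{align}
Since $b\le a$, inequality \eqref{inv1} implies \eqref{inv2} wherever $\widetilde A\ge0$. The set of these points is compact and contains $(0,0)$. Choose $(a,b)$ in it with $a+b$ maximal. We claim that $a=1$. Suppose that $a<1$. In each of the three cases below we find a point of the set with larger $a+b$.
\smallskip

Case 1. Assume that $\beta$ is constant on $[a,a+\e]$ for some $\e>0$. Move to $(a+\e,b)$. By \eqref{Ya}, the function $qY$ increases by at least $\omega k\e$. By \eqref{Wtriv}, the change in $\Psi$ is thus at most the change in $\widetilde A$, which is at most $k\e-\omega k\e=-r\e$. Both inequalities persist.
\smallskip

Case 2. Assume that Case 1 fails and that $\nu(a,b)=d$. Lemma \ref{gain} gives $H[t_{b+\e}\mid Z_{a,b}]=0$ for small $\e$. Hence $\beta$ is constant on $[b,b+\e]$, and in particular $b<a$. Move to $(a,b+\e)$. By \eqref{Yb}, the function $qY$ increases by at least $\omega k\e$. The change in $W$ is at most that in $\widetilde A$, so \eqref{inv2} persists. By \eqref{degree}, the latter change is at most
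$$\sum_{j\ge2}(j-1)n_j\e\le(\omega k+r)\e.$$
Thus $\Psi$ increases by at most $r\e$. Since $[b,b+\e]\subset\mc Z$, inequality \eqref{inv1} persists.
\smallskip

Case 3. Assume that Case 1 fails and that $\nu(a,b)<d$. Put
$$k'=\sum_{2\le j\le h}n_j,\qquad k''=\sum_{2\le j\le h}(j-1)n_j,\qquad v=\frac{\omega k-k'}{k''}.$$
We make two exceptions. If $k''=0$, or if $b=a$ and this quotient exceeds $1$, we take $v=1$. The first condition in \eqref{slope} holds in all cases. The second is trivial under hypothesis (i) of Theorem \ref{det}. Under (ii) we have $v=1$, and it holds with equality. Under (iii) we have $k''\le3k$ by \eqref{degree}, so $v\ge\frac13$ and $\kappa(1+(s-1)v)\le\kappa(s+2)v\le qv$.

Move to $(a+\e,b+v\e)$, with a small $\e$ given by Lemma \ref{step}. Then $\Psi$ increases by at most $\eta\e$. Since Case 1 fails and $\mc Z_0$ is a finite union of intervals, $(a,a+\e)$ is disjoint from $\mc Z_0$. So \eqref{inv1} persists. Apart from the two exceptions, $\widetilde A$ does not change, and \eqref{inv2} persists. In the exceptional cases, either $A=\omega k$ at the new point or this point is on the diagonal. So $\widetilde A\ge0$ there, and \eqref{inv2} follows from \eqref{inv1}.
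\smallskip

This proves that $a=1$. By \eqref{Wtriv}, \eqref{Yb} and \eqref{inv2},
$$\Psi(1,1)\le\Psi(1,b)+\omega k-A(1,b)=\Psi(1,b)-\widetilde A(1,b)\le2\eta.$$
Letting $\eta\to0$ gives the first assertion.

Now let $\kappa=0$ and $\omega=s=2$, and put $Y_2(a)=da-2\Gamma(a)+H[t_a]$. Take the largest $a$ with $W(a,a)\le qY_2(a)+\eta a$, and suppose that $a<1$. If $\nu(a,a)=d$, then $\beta$ and $\Gamma$ are constant on some interval $[a,a+\e]$. Across it $qY_2$ increases by at least $2k\e$, while $W$ increases along the diagonal by at most $2k\e$. If $\nu(a,a)<d$, we use \eqref{Wstep} with $v=1$. The term $q\nu v\e$ can be omitted there because $\kappa=0$. Also $f(\e)\le Y_2(a+\e)-Y_2(a)$, because $H[t_{a+\e}\mid Z_{a+\e,a}]\le H[t_{a+\e}\mid t_a]$. In both cases $a$ is not maximal. Hence $a=1$, and the second assertion follows.
\end{proof}

\section{Some probability}\label{random}

Here we prove Proposition \ref{randprop}. We may assume that $\sigma$ is small. We write $\lambda=\sigma^{C_0}$, with $C_0$ large in terms of $n$ and $s$, and $\Theta=1/(\rho\sigma)$.

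We use two facts about polynomials of bounded degree. The first is Wongkew's theorem \cite{Wo}: the $r$-neighborhood of a real algebraic set of bounded degree and codimension $c$ occupies a proportion $O((r/R)^c)$ of any ball of radius $R$. The second is the following, where $C_1$ depends only on $d$ and the degree.
\begin{itemize}
\item[(P)] If $P\ne0$ is a polynomial map, then the set $\{z\in[0,1]^d:|P(z)|\lesssim\sigma^{C_1}\sup_{[0,1]^d}|P|\}$ meets $O(\sigma^{1-d})$ cubes of $\mc D_\sigma$.
\end{itemize}
Indeed, this set has measure $O(\sigma)$ by the Remez inequality \cite{BG}. A cube that meets it is either contained in it or meets a fixed level set of $|P|^2$, to which Wongkew's theorem applies.

Fix $\tau$ and put $\mc G(z)=\rho^{1-s}\nabla G(z_\tau+\rho z)$. For $Q\in\mc D_\sigma$ and dyadic $\ell\in[\sigma,1]$, let $\Xi(Q,\ell)=\Xi_{i,v}$, where $2^{-i}=\rho\ell$ and $2^{-i}v$ is the corner of the cube in $\mc D_{\rho\ell}$ that contains $z_\tau+\rho Q$. The contribution of this coefficient to $\mc G$ equals
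\begin{equation}\label{bump}
(i+1)^{-2}\ell^{s-1}\,\Xi(Q,\ell)\quad\text{on }Q,
\end{equation}
and it vanishes at $l^\infty$ distance more than $3\ell$ from $Q$. Note that $i\lesssim\log\Theta$. The next lemma is a moment computation of the kind used with local nondeterminism \cite{Be}.

\begin{lem}\label{moment}
Let $0\le\nu\le d$ and $R\ge1$. For $Q\in\mc D_\sigma$ let $\mc A_Q$ be an event depending only on $\mc G|_Q$. Suppose that for each dyadic $\ell\in[\sigma,1]$, the probability of $\mc A_Q$ given all coefficients other than $\Xi(Q,\ell)$ is at most $R(\sigma/\ell)^\nu$. Then for every integer $M\ge1$,
$$\EE\Big(\sum_Q1_{\mc A_Q}\Big)^M\lesssim_M\big(R\,\sigma^{\nu-d}\log\tfrac2\sigma\big)^M.$$
\end{lem}

\begin{proof}
Expand the power as a sum over $Q_1,\ldots,Q_M$. Let $r$ be the $l^\infty$ distance from $Q_M$ to the other cubes. If $r\ge4\sigma$, choose a dyadic $\ell\in(r/8,r/4]$. Then $\Xi(Q_M,\ell)$ has no influence on the first $M-1$ events. So including the last event multiplies the probability by $O(R(\sigma/(\sigma+r))^\nu)$, and this bound is trivial if $r<4\sigma$. Its sum over $Q_M$ is $O_M(R\sigma^{\nu-d}\log\frac2\sigma)$. Now induct on $M$, using $\ell=1$ when $M=1$.
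\end{proof}

By Markov's inequality, the probability that more than $\Theta^\e R\sigma^{\nu-d}$ of the events occur decays faster than any power of $\Theta$. By the Borel--Cantelli lemma, this bound on the count holds almost surely, up to a constant, simultaneously for all $\tau,\sigma$ and for $\Theta^{O(1)}$ prescribed families of events.

This allows us to treat certain parameters as deterministic. The difference $\mc G-\nabla G_\tau$ is a polynomial with coefficients $\Theta^{O(1)}$. In each application below we replace this polynomial, the subspace $U$ and any vectors involved by the nearest points in fixed nets, whose mesh is a large negative power of $\Theta$. This changes the thresholds only by constant factors.

\begin{proof}[Proof of Proposition \ref{randprop}(a)]
Here $m=1$. For $h=1$ the defect is never positive, so let $h=2$. We have $\pi_1(z)=[\mathrm{Id},B(z)]$, where $B=(\nabla G_\tau)^T$ is a bounded $d\times k$ matrix. Fix $U$, and consider the points $z$ where $\rk_\lambda(\pi_1(z)|_U)$ has a given value $r$. Put $e=\dim U-r$ and $c=d-r$. The defect at these points is $e-\frac kdr$, and $e\le k$ by \eqref{kernel}. Assume that the defect is positive, so that $e,c\ge1$.

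The matrices $B$ for which $[\mathrm{Id},B]$ has rank at most $r$ on $U$ form an algebraic set $\Sigma$ of codimension $ec$. Indeed, $B\mapsto\ker[\mathrm{Id},B]$ is a chart for the Grassmannian of $k$-planes, and the $k$-planes meeting $U$ in dimension at least $e$ have codimension $e(n-k-\dim U+e)=ec$.

Suppose that $Q\in\mc D_\sigma$ contains one of our points. Then $\pi_1(z_Q)$ is within $O(\sigma)$ of a map that has rank at most $r$ on $U$. Multiplying that map by the inverse of its first $d\times d$ block, we see that $B(z_Q)$ is within $O(\sigma)$ of $\Sigma$. By \eqref{bump} and Wongkew's theorem, the conditional probability of this event is $O((\sigma\ell^{-1}\log^2\Theta)^{ec})$. By Lemma \ref{moment}, our points meet $O_\e(\Theta^\e\sigma^{\min\{ec,d\}-d})$ cubes.

The defect is at most $k-\frac kdr=\frac kdc$. If it exceeds $\frac kd(\nu-1)$, then $ec\ge c\ge\nu$. This proves $\frac kd$-transversality. If $k\ge d$, a positive defect forces $e\ge r+1$, and so $ec\ge(r+1)(d-r)\ge d$. This proves $0$-transversality.
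\end{proof}

Part (b) needs three lemmas. The first is deterministic. Rank inequalities of this type for Parsell--Vinogradov systems were proved by Guo and Zhang \cite{GZ}.

\begin{lem}\label{poly}
If $h\le m$ and $U\subset\mc V_h$, then $\{z:\df_\lambda(U,z)>0\}$ meets $O(\sigma^{1-d})$ cubes of $\mc D_\sigma$.
\end{lem}

\begin{proof}
Identify $U$ with a space of polynomials of degree at most $h$ without constant term. Let the rank of $\pi_1(z)|_U$ attain its maximum $r$ at $z_0\in\R^d$. By the constant rank theorem, near $z_0$ every member of $U$ is a smooth function of $r$ fixed members with independent differentials. If a member vanishes to order $j$ at $z_0$, up to a constant, then its leading term is a form of degree $j$ in these $r$ differentials. Hence
$$\dim(U\cap\ker\pi_l(z_0))\le\sum_{l<j\le h}\binom{r+j-1}j\le\frac rdk_l.$$
It follows that the polynomial
$$P_{U,l}(z)=\sum_{(r_1,r_2):\ \dim U-r_2\le k_lr_1/d}\big|\wedge^{r_1}(\pi_1(z)|_U)\big|^2\,\big|\wedge^{r_2}(\pi_l(z)|_U)\big|^2$$
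is not zero. Here $|\cdot|$ is the Hilbert--Schmidt norm. By compactness of the Grassmannian, $\sup_{[0,1]^d}P_{U,l}\gtrsim1$. If the $l$-th expression in $\df_\lambda(U,z)$ is positive, then each term of the sum is $O(\lambda^2)$. Apply (P).
\end{proof}

\begin{lem}\label{big}
Almost surely, for all $\tau,\sigma$ and all $U$ with $\dim U\ge d_m+2d$, the set $\{z:\rk_\lambda(\pi_1(z)|_U)<d\}$ meets $O_\e(\Theta^\e)$ cubes of $\mc D_\sigma$.
\end{lem}

\begin{proof}
The space $U$ contains orthonormal vectors $(0,\chi_1),\ldots,(0,\chi_{2d})$ with $\chi_i\in\R^{n_s}$. If $Q$ meets the set, there are $z$ in a fixed $\lambda$-net of $Q$ and $\mathbf e$ in a fixed $\lambda$-net of the unit sphere of $\R^d$ such that $|\chi_i^T\nabla G_\tau(z)\mathbf e|\lesssim\lambda$ for all $i$. There are $O(\lambda^{1-2d})$ pairs $(z,\mathbf e)$, and the vector $(\chi_i^T\Xi\,\mathbf e)_i$ has bounded density. By \eqref{bump}, the conditional probability is
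$$\lesssim\lambda^{1-2d}(\lambda\sigma^{1-s}\log^2\Theta)^{2d}\le\sigma^d\log^{4d}\Theta,$$
if $C_0\ge2ds$. Apply Lemma \ref{moment} with $\nu=d$.
\end{proof}

\begin{lem}\label{crit}
Almost surely, for all $\tau,\sigma$ and all unit vectors $\xi\in\R^n$, the set $\{z:|\pi_1(z)\xi|\le\lambda\}$ meets $O_\e(\Theta^\e\sigma^{1-d})$ cubes of $\mc D_\sigma$.
\end{lem}

\begin{proof}
Let $f(z)=\pi_1(z)\xi$, and let $\gamma$ be the length of the component of $\xi$ of degree $s$. If $\gamma\le\sigma^{C_1}$, then $f$ is within $O(\sigma^{C_1})$ of a polynomial of size $\sim1$, and (P) applies. So assume $\gamma>\sigma^{C_1}$. Then $\lambda\le\gamma\sigma^{s-1}$. Moreover $f/\gamma$ is the sum of $\chi^T\mc G$, for a unit vector $\chi$, and a polynomial with coefficients $\Theta^{O(1)}$.

Let $K\sim\Theta^\e$ be a power of two. Call a dyadic cube $Q$ of side length $\sigma'\ge\sigma$ {\em flat} if $|f(z_Q)|\le K^{C_1}\gamma(\sigma')^{s-1}$. By \eqref{bump}, the conditional probability that $Q$ is flat is $O((K^{C_1}\log^2\Theta)^d(\sigma'/\ell)^d)$. By Lemma \ref{moment} at scale $\sigma'$, there are $O_\e(K^{C_1d+1})$ flat cubes of each size.

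On $Q$, the function $f$ is within $O(\gamma(\sigma')^{s-1})$ of its Taylor polynomial $P$ of degree $m-1$ at $z_Q$. If $Q$ is not flat, the part of our set inside $Q$ therefore lies in $\{|P|\lesssim K^{-C_1}\sup_Q|P|\}$. By (P), it meets $O(K^{d-1})$ subcubes of side length $\sigma'/K$. So the number $N_i$ of cubes of side length $K^{-i}$ needed to cover our set satisfies
$$N_{i+1}\lesssim_\e K^{d-1}N_i+K^{C_1d+1+d}.$$
After $O(1/\e)$ steps we reach scale $\sigma$, with the bound $O_\e(K^{O(1)}\sigma^{1-d})$. This suffices, as $\e$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{randprop}(b)]
Suppose first that $h\le m$, or that $n_s=0$. The defect is at most $d_m$, so in both assertions only $\nu=1$ has to be checked. This is Lemma \ref{poly}.

Now let $h=s$. By \eqref{kernel}, a positive defect forces $U\ne\{0\}$ and $\rk_\lambda(\pi_1(z)|_U)<d$. If $d=1$ this rank is zero, and Lemma \ref{crit}, applied to any unit vector in $U$, gives $0$-transversality.

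Finally assume $n_s\ge d\kappa$, where $\kappa=d_m+2d$. If $\dim U\ge\kappa$, Lemma \ref{big} gives the required bound for all $\nu$. If $\dim U<\kappa$, the defect is less than $\kappa$, and only $\nu=1$ matters. Since $k_l/d\ge n_s/d>\dim U$, a positive defect again forces $\rk_\lambda(\pi_1(z)|_U)=0$. Lemma \ref{crit} completes the proof.
\end{proof}

\section{Smoother manifolds}\label{smooth}

List the degrees of the nonconstant monomials in $d$ variables, with multiplicity, as $j_1\le j_2\le\ldots$, and put
$$\mc Q(s)=\sum_{i=1}^n\min\{j_i,s\}.$$
The obstruction to smoothness is a Knapp example on a cube much larger than the cubes in \eqref{dec}.

\begin{prop}\label{necessary}
If a $d$-dimensional manifold in $\R^n$ of class $C^s$, $s\ge2$, is optimal, then $\mc Q(s)\le d+4k$.
\end{prop}

\begin{proof}
Fewer than $i$ nonconstant monomials have degree less than $j_i$. So the Gram--Schmidt process gives an orthonormal basis $\mathbf b_1,\ldots,\mathbf b_n$ with $\mathbf b_i\perp\partial^\alpha\Phi(0)$ whenever $1\le|\alpha|<\min\{j_i,s\}$. By Taylor's formula,
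$$|\mathbf b_i\cdot(\Phi(t)-\Phi(0))|\lesssim\rho^{\min\{j_i,s\}}\quad\text{for }t\in[0,\rho]^d.$$
Let $\delta=N^{-1/2}$, let $\rho\sim N^{-1/s}$ be dyadic with $\rho\ge\delta$, and take $g=1_{[0,\rho]^d}$ and $p=2+\frac{4k}d$. Then $|Eg|\gtrsim\rho^d$ on a box of volume $\sim\rho^{-\mc Q(s)}$ inside the ball $B_N$ centered at the origin. Hence
$$\|Eg\|^p_{L^p(w_{B_N})}\gtrsim\rho^{2d+4k-\mc Q(s)}.$$
For each of the $(\rho/\delta)^d$ cubes $\Delta\subset[0,\rho]^d$ we have $|E_\Delta g|\le\delta^d$. Plancherel's theorem in the first $d$ variables gives $\|E_\Delta g\|^2_{L^2(w_{B_N})}\lesssim\delta^dN^k$. Therefore
$$\sum_\Delta\|E_\Delta g\|^p_{L^p(w_{B_N})}\lesssim\rho^d\delta^{4k}N^k=\rho^dN^{-k}.$$
We conclude that $D_{\mc M}(N,p)^p\gtrsim N^k\rho^{d+4k-\mc Q(s)}$, while \eqref{optimal} asserts that $D_{\mc M}(N,p)^p\lesssim_\e N^{k+\e}$.
\end{proof}

Under the hypotheses of Theorem \ref{threshold}, the computation in Section \ref{trans} shows that $\mc Q(s(d,n))=d+4k$. Moreover $j_n>s(d,n)$. Indeed, $j_n\ge5>s(d,n)$ except when $(d,n)=(1,7)$, and in that case $j_n=7$ and $s(d,n)=5$. So $\mc Q(s)>d+4k$ for all $s>s(d,n)$. This completes the proof of Theorem \ref{threshold}.
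\medskip

Taking $s$ large in Proposition \ref{necessary}, we see that an optimal $C^\infty$ manifold can exist only if
\begin{equation}\label{smoothcond}
j_1+\cdots+j_n\le4n-3d.
\end{equation}
This means $n\le6$ for $d=1$, $n\le22$ for $d=2$, and $n\le55$ for $d=3$. For curves the condition is also sufficient, as noted in Section \ref{trans}. For $d\ge2$ and $n<6d\binom{d+4}4$, Theorem \ref{main} provides optimal manifolds, but we have not determined how smooth they can be.

\begin{question}
Let $d\ge2$. Does \eqref{smoothcond} guarantee that there is an optimal $d$-dimensional manifold of class $C^\infty$ in $\R^n$?
\end{question}

\end{document}
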